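# The Lorentzian Lichnerowicz conjecture for groups of exponential growth or with non-abelian nilradical

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pecastaing proved that a closed Lorentzian manifold with an essential conformal action of $\mathrm{SL}(2,\mathbb R)$ is conformally flat. We prove the same conclusion, for smooth metrics in every dimension $n\ge3$, for every connected Lie group that has exponential growth or a non-abelian nilradical. For non-abelian nilpotent groups we show moreover that the universal cover of the manifold is that of the Einstein universe. The main new tool is that a divergent sequence of conformal diffeomorphisms of a closed Lorentzian manifold can be equicontinuous only on conformally flat open sets.

## 1. Introduction

Throughout, $(M,g)$ is a closed connected $C^\infty$ Lorentzian manifold of dimension $n\ge3$. A group of conformal transformations is *essential* if it preserves no metric in the conformal class of $g$. The Lorentzian Lichnerowicz conjecture [DG] asserts that $M$ is conformally flat whenever $\mathrm{Conf}(M)$ is essential. We write $W$ for the Weyl tensor if $n\geq4$ and for the Cotton tensor if $n=3$, so that conformal flatness means $W=0$.

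### Previously known results

- Pecastaing [P1] proved that $M$ is conformally flat if a group locally isomorphic to $\mathrm{SL}(2,\mathbb R)$ acts essentially.
- Frances and Melnick [FM1] proved that if a nilpotent group of the maximal possible degree, which is three, acts conformally, then $M$ is a quotient of the universal cover $\widetilde{\mathrm{Ein}}{}^{1,n-1}$ of the Einstein universe.
- Pecastaing [P2] studied essential solvable groups. He proved that *some open subset* is conformally flat under algebraic hypotheses that include a non-abelian nilradical. This gives flatness of $M$ when $g$ is real-analytic. His method leaves out a family of semidirect products of abelian groups, which includes the affine group of the line.
- For *real-analytic* metrics, the conjecture is known for connected groups in dimension three [FM3], and for finite fundamental group [MP]. Dumitrescu, Frances, Melnick, Pecastaing and Zeghib [DFMPZ] proved that an analytic $M$ is conformally flat if some conformal vector field has a locally essential zero. After [FM2], the case to be treated there was that of a zero with non-zero divergence.
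- Mehidi [Me] proved the conjecture for compact quotients of conformally homogeneous spaces.

### New results

**Theorem 1.** *Let a connected Lie group $H$ act conformally and essentially on $M$, with discrete kernel. Assume one of the following:*

1. *for some $X\in\mathfrak h$, the operator $\operatorname{ad}X$ has an eigenvalue with non-zero real part (equivalently, $H$ has exponential volume growth);*
2. *the nilradical of $\mathfrak h$ is not abelian.*

*Then $M$ is conformally flat.*

Case 1 contains the main theorem of [P1], which we do not use. It also covers the two-dimensional affine group, and every group of exponential growth in the family left out in [P2]. To my knowledge, case 1 is new even for analytic metrics. Case 2 removes the analyticity assumption from the corresponding result of [P2]. For nilpotent groups we get a global conclusion, which extends that of [FM1] to essential groups of degree two.

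**Theorem 2.** *If a connected non-abelian nilpotent Lie group acts conformally and essentially on $M$, with discrete kernel, then the universal cover of $M$ is conformally diffeomorphic to $\widetilde{\mathrm{Ein}}{}^{1,n-1}$.*

The proofs rest on two results that require no algebraic hypothesis.

**Theorem 3.** *Let $(f_k)$ leave every compact subset of $\mathrm{Conf}(M)$. If $(f_k)$ is equicontinuous on an open set, then that open set is conformally flat.*

This is false for non-compact manifolds, by Alekseevsky's examples [A].

**Theorem 4.** *Let $X$ be a conformal vector field on $M$. Then $\int\operatorname{div}X\,d\mu=0$ for every $X$-invariant probability measure $\mu$ on $\operatorname{supp}W$. In particular, a zero of $X$ with non-zero divergence has a conformally flat neighbourhood.*

The last assertion is a $C^\infty$ version of the key result of [DFMPZ].

Theorem 1 applies to manifolds with no action of $\mathfrak{sl}(2,\mathbb R)$. For example, compose a generator of the deck group of $\widetilde{\mathrm{Ein}}{}^{1,2}$ with a small spacelike translation, and take the quotient by this element. Its conformal Lie algebra is the solvable algebra $\mathfrak{so}(1,1)\ltimes\mathbb R^3$. It is essential because the translations have a zero of order two.

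We do not prove the full conjecture. The connected groups not covered are those with polynomial growth and abelian nilradical, such as $\mathbb R$.

**Ideas taken from elsewhere.** The use of Pesin theory in §4 and the open-and-closed scheme in §5 are adapted from [P1]. Excluding a saddle by finding contraction elsewhere in $M$ is also the strategy of [DFMPZ] in the analytic case. The computation for null translations in §6 is that of [FM1, FM2].

## 2. Preliminaries

Fix a Riemannian metric, with norm $|\cdot|$, by reversing the sign of $g$ on a timelike line field. For a conformal map $f$ write $f^*g=\lambda_f^2g$. The singular values of $Df$ have the form
$$\lambda_f m,\ \lambda_f,\dots,\lambda_f,\ \lambda_f/m,\qquad m\ge1. \tag{2.1}$$
If $\varphi^t$ is the flow of a conformal field $X$ and $\lambda_t=\lambda_{\varphi^t}$, then
$$\tfrac{d}{dt}\log\lambda_t(x)=\tfrac1n\operatorname{div}X(\varphi^tx).$$

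### 2.1. Quoted theorems

**(F)** [F, Theorem 1.2]. If conformal immersions between Lorentzian $n$-manifolds converge locally uniformly on a connected open set, then they converge in $C^\infty$ and the limit has constant rank. The limit is a conformal immersion, a constant map, or locally a submersion onto a null geodesic whose fibres are degenerate hypersurfaces.

**(ASZ)** [AS, Z]. The Killing algebra of a closed Lorentzian manifold is the direct sum of a compact semisimple algebra, an abelian algebra, and one of the following: $0$, $\mathfrak{sl}(2,\mathbb R)$, a Heisenberg algebra, an oscillator algebra. In particular, it contains $\mathfrak{sl}(2,\mathbb R)$ if one of its adjoint operators has a non-zero real eigenvalue.

**(P)** [P2, Theorems 2 and 3]. If a connected solvable group of conformal transformations of $M$ is essential, so is its nilradical. If a connected non-abelian nilpotent group acts essentially with discrete kernel, then the last non-zero term of the lower central series of its Lie algebra is a line $\mathbb RZ$, and $Z$ and $DZ$ vanish simultaneously at some point.

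We use (P) only in the last subsection of §6.

### 2.2. The Cartan connection

We recall standard facts; see [BEG, ČS] and [DFMPZ, §3].

Give $\mathbb R^{2,n}$ the basis $e_0,\dots,e_{n+1}$ and the form $2x_0x_{n+1}+2x_1x_n+x_2^2+\dots+x_{n-1}^2$. Let $P\subset \mathrm O(2,n)$ be the stabilizer of the ray $\mathbb R_{>0}e_0$. It contains
$$G_0=\{\operatorname{diag}(r,A,r^{-1}):r>0,\ A\in \mathrm O(1,n-1)\}.$$
The usual complement $\mathfrak g_{-1}$ of $\mathfrak p$ consists of elements $\xi_v$, for $v\in\langle e_1,\dots,e_n\rangle$, with $\xi_ve_0=v$. The group $G_0$ acts on it by $v\mapsto r^{-1}Av$.

The conformal structure defines a principal $P$-bundle $\pi:B\to M$ with a Cartan connection $\omega$. The group $\mathrm{Conf}(M)$ acts freely and properly on $B$, preserving $\omega$ [K, Theorem I.3.2]. Let $\exp(b,\xi)$ be the time-one image of $b$ under the vector field $\omega^{-1}(\xi)$. The maps $\xi\mapsto\pi\exp(b,\xi)$ are charts near $0\in\mathfrak g_{-1}$, and they send null lines through $0$ to null geodesics.

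If $f$ is conformal and $f(b)=b'd$ with $d\in G_0$, then
$$f(\pi\exp(b,\xi))=\pi\exp(b',\operatorname{Ad}(d)\xi). \tag{2.2}$$
This has the following immediate consequence.

**Lemma 2.1.** *Suppose $f_k(b_k)=b_k'd_k$, where $b_k,b_k'$ stay in a compact set, $d_k\in G_0$, and $\operatorname{Ad}(d_k)|_{\mathfrak g_{-1}}$ is bounded. Then the $f_k$ are uniformly Lipschitz on balls of a fixed radius around $\pi(b_k)$.*

The tractor bundle $\mathcal T=B\times_P\mathbb R^{2,n}$ has a metric connection $\nabla$, with curvature $\Omega$, and a null line subbundle $\mathcal L$ corresponding to $e_0$. We have $TM=\operatorname{Hom}(\mathcal L,\mathcal L^\perp/\mathcal L)$. Evaluating $\omega$ on the lift of a conformal field $X$ gives a section $s_X$ of $\mathfrak{so}(\mathcal T)$, and $X$ is the map $\ell\mapsto s_X\ell \bmod\mathcal L$. We use three facts.

**(T1)** The section $s_X$ is invariant under the flow of $X$, and it vanishes nowhere if $X\neq0$. Moreover
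$$\nabla_vs_X=\Omega(v,X),\qquad s_{[X,Y]}=-[s_X,s_Y]+\Omega(X,Y).$$
In particular, $s_X$ is parallel along any curve to which $X$ is tangent.

**(T2)** At a zero $p$ of $X$, the endomorphism $s_X$ preserves $\mathcal L$ and induces the linearization $DX(p)$ on $\operatorname{Hom}(\mathcal L,\mathcal L^\perp/\mathcal L)$. If $X\ne0$ and also $DX(p)=0$, then $s_X=\ell\wedge m$ with $\ell\in\mathcal L$ and $m\in\mathcal L^\perp\setminus\mathcal L$. In that case, in coordinates centred at $p$,
$$X(x)=2\beta(x)x-g_p(x,x)\beta^\sharp+O(|x|^3) \tag{2.3}$$
for some non-zero covector $\beta$.

**(T3)** The tangent line of a null geodesic $c$ corresponds to a totally isotropic plane $E_c\supset\mathcal L$, which is parallel along $c$. In a parallel trivialization of $E_c$, the line $\mathcal L$ defines a local diffeomorphism from the parameter interval to $\mathbb{RP}^1$. Its lift to $\widetilde{\mathbb{RP}}{}^1$ is the *development* of $c$. It is conformally invariant, up to projective transformations.

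### 2.3. Collapse

A sequence in $\mathrm{Conf}(M)$ *collapses near $x$* if it converges uniformly on a neighbourhood of $x$ to a map of rank at most one. A point $x$ is a *collapsing point* of a flow $\varphi^t$ if some sequence $\varphi^{t_k}$ collapses near $x$. The collapsing points form an open invariant set.

**Lemma 2.2.** *If $(f_k)$ leaves every compact subset of $\mathrm{Conf}(M)$ and is equicontinuous near $x$, then a subsequence collapses near $x$.*

*Proof.* Apply the Arzelà–Ascoli theorem and (F). If the limit were a conformal immersion, the lifts of the subsequence would converge at a point of $B$, contradicting properness. ∎

## 3. Collapse implies flatness

We first give a geometric lemma, which will be used twice.

**Lemma 3.1.** *Let $U_0\subset U_1\subset U\subset M$, with $U_1$ and $U$ open, and let $\kappa$ be a smooth field of null lines on $U$. Let $N$ be a convex normal neighbourhood of a point $w\in\overline{U_0}$. Assume that:*

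- *every null geodesic of $N$ that meets $U_0$ in a direction other than $\kappa$ lies in $U_1$;*
- *every null geodesic of $N$ that meets $U_1$ in a direction other than $\kappa$ lies in $U$.*

*Then, near $w$, the complement of $U$ is contained in a smooth image of an open subset of $\mathbb R^2$.*

*Proof.* We may assume $w\notin U$. On $N\times N$ put $\Gamma(x,y)=g(\exp_x^{-1}y,\exp_x^{-1}y)$, and let $\mathcal C=\{\Gamma(w,\cdot)=0\}$ be the light cone of $w$.

We first show that $U_1$ meets $\mathcal C$. Use normal coordinates at $w$ and take $z\in U_0$ close to $w$. Null vectors span the tangent space. So there is a unit null vector $v\notin\kappa$ at $z$ with $|g_w(z,v)|\ge c|z|$, where $c>0$ does not depend on $z$. For fixed $A$ and $|t|\le A|z|$,
$$\Gamma(w,\exp_z tv)=g_w(z,z)+2t\,g_w(z,v)+O(|z|^3).$$
If $A$ is large and then $z$ is close enough to $w$, this changes sign. We obtain $z_0\in U_1\cap\mathcal C$, and $z_0\ne w$.

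Choose a short curve $z(\sigma)$ in $U_1\cap N$ with $z(0)=z_0$, transverse to $\mathcal C$. By the implicit function theorem, every $y$ near $w$ satisfies $\Gamma(y,z(\sigma))=0$ for some small $\sigma$. If $y\notin U$, the null geodesic from $z(\sigma)$ to $y$ must start in the direction $\kappa$. These exceptional geodesics form a smooth one-parameter family. ∎

Theorem 3 follows from Lemma 2.2 and the next proposition.

**Proposition 3.2.** *If $(f_k)$ collapses near $x$, then $W_x=0$.*

*Proof.* Let $f$ be the limit near $x$. If $n=3$, then $W$ is an invariant covariant tensor, skew in two of its arguments. Hence $W=\lim f_k^*W=f^*W=0$, since $f$ has rank at most one. Assume from now on that $n\ge4$.

*An invariant length.* For a null vector $v\neq0$, the map $e\mapsto W(e,v)v$ induces a symmetric endomorphism $W_v$ of the Euclidean space $v^\perp/\mathbb Rv$. Put
$$F(v)=(\operatorname{tr}W_v^2)^{1/4},\qquad F(0)=0.$$
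The function $F$ is continuous and conformally invariant. It satisfies $F(tv)=|t|F(v)$ and $F(v)\le C|v|$. So null curves have a conformally invariant length $L(c)=\int F(c')$.

The algebraic Weyl tensors with $W_v=0$ for all null $v$ form a proper $\mathrm O(1,n-1)$-invariant subspace. By irreducibility this subspace is zero.

Suppose that $W_x\ne0$. Then $F(v)>0$ for some null $v$ at $x$, and $F(Df\,v)=F(v)$ by $C^1$ convergence. By (F), $f$ is a submersion onto a null geodesic on which $F>0$ near $f(x)$. Parametrize an embedded piece of this geodesic as $\Delta:[-\delta,\delta]\to M$, with $\Delta(0)=f(x)$ and $F(\Delta')=1$.

Let $U$ be the set of all points of $M$ near which $f_k$ converges uniformly to a map $\Delta\circ u$, where $u$ is a submersion into $(-\delta,\delta)$. The set $U$ is open and contains $x$, and $u$ is a well-defined smooth function on $U$. By (F), $\ker du=\kappa^\perp$ for a smooth null line field $\kappa$. Invariance of $F$ gives
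$$|du(v)|=F(v)\quad\text{for all null }v\in TU.$$
In particular, $du$ is bounded on $U$.

*Step 1. Let $c:[0,1]\to M$ be a null geodesic with $c(0)\in U$, $c'(0)\notin\kappa$ and $|u(c(0))|+L(c)<\delta$. Then $c$ lies in $U$, and $|u(c(t))-u(c(0))|\le L(c)$.*

Consider the geodesics $c_v$ with null initial vector $v$ close to $c'(0)$, based at points $z$ close to $c(0)$. Uniformly in $v$,
$$Df_k\,v\to du(v)\,\Delta'(u(z))\ne0.$$
So the geodesics with initial vectors $Df_k\,v$ converge in $C^1$ to the corresponding pieces of $\Delta$, on which $F>0$. The point $f_k(c_v(t))$ lies on such a geodesic, at $F$-length $L(c_v|_{[0,t]})$ from its origin. Therefore
$$f_k(c_v(t))\longrightarrow\Delta\big(u(z)\pm L(c_v|_{[0,t]})\big)$$
uniformly in $(v,t)$, where the sign is that of $du(v)$. The points $c_v(t)$ fill a connected neighbourhood of $c$. By (F) the limit has constant rank there, and this rank is one. This proves Step 1.

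*Step 2. The set $Q=\{z\in U:|u(z)|\le\delta/2\}$ is closed in $M$.*

Otherwise there is $w\in\overline Q\setminus U$. Choose a convex normal neighbourhood of $w$ in which all null geodesics have $F$-length less than $\delta/4$. By Step 1, Lemma 3.1 applies with $U_0=Q$ and $U_1=\{|u|<3\delta/4\}$. So in a small normal coordinate ball $N'$ around $w$, the set $N'\setminus U$ has Hausdorff dimension at most $2<n-1$.

Almost every line in any given direction avoids this set. Hence $U\cap N'$ is dense and connected, and $u$ extends to a Lipschitz function on $N'$. Shrink $N'$ so that $|u|<3\delta/4$ on it and the coordinate field $\partial_0$ is timelike. Since $du$ is null and non-zero, $\partial_0u$ has constant sign on $U\cap N'$. Thus $u$ is monotone along every $\partial_0$-line in $N'$.

Let $\mathcal C$ be the light cone of $w$ in $N'$. At a point of $\mathcal C\cap U$, the generator of $\mathcal C$ is tangent to $\kappa$, since otherwise Step 1 would give $w\in U$. So the derivative of $u$ along the generator vanishes at such a point. The set $\mathcal C\setminus U$ has measure zero in $\mathcal C$. By Fubini's theorem, the Lipschitz function $u$ is constant on almost every generator. By continuity, $u=u(w)$ on $\mathcal C$.

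Every point near $w$ outside the cone lies on a $\partial_0$-segment joining the past half of $\mathcal C$ to the future half. By monotonicity, $u=u(w)$ at all such points. This is impossible, since $u$ is a submersion on a dense set.

*Step 3. Conclusion.* Since $M$ is compact, $Q$ is compact. So $f_k\to\Delta\circ u$ uniformly on $Q$. Also $|u|=\delta/2$ on $\partial Q$.

Let $D$ be a small open ball around $\Delta(0)$ whose closure avoids $\Delta(\pm\delta/2)$. For large $k$, the ball $D$ contains $f_k(x)\in f_k(Q)$ and avoids $\partial f_k(Q)=f_k(\partial Q)$. Hence $D\subset f_k(Q)$. Letting $k\to\infty$, we find that $D$ is contained in the arc $\Delta$, which is absurd. ∎

## 4. Distortion of a single flow

In this section $X$ is a conformal field with flow $\varphi^t$. Call a compact invariant set $K$ *non-collapsing* if it is the closure of its interior and contains no collapsing point of $\varphi^t$.

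By Proposition 3.2, $W$ vanishes on the open set of collapsing points. So $\operatorname{supp}W$ is non-collapsing, and Theorem 4 follows from the next result.

**Proposition 4.1.** *If $K$ is non-collapsing, then $\int\operatorname{div}X\,d\mu=0$ for every invariant probability measure $\mu$ on $K$. Consequently $\log\lambda_t=o(|t|)$ on $K$ as $t\to\pm\infty$.*

The main case is that of a fixed point.

**Lemma 4.2.** *A zero $p$ of $X$ with $\operatorname{div}X(p)\neq0$ lies in no non-collapsing set.*

*Proof.* After reversing time if necessary, $s_X$ acts on $\mathcal L_p$ by a scalar $a>0$. Its eigenvalues on $\mathcal L_p^\perp/\mathcal L_p$ have real parts $b,0,\dots,0,-b$, with $b\ge0$. By (T2), those of $DX(p)$ have real parts
$$b-a,\ -a,\dots,-a,\ -a-b.$$
If $b<a$, then $p$ is a sink and hence a collapsing point.

Assume $b\ge a$. Then $b-a$ is a simple real eigenvalue with a null eigenline. The null geodesic $c$ through $p$ tangent to this line is invariant under the flow.

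By (T1), $s_X$ is parallel along $c$. Let $E^+$ and $E^-$ be the sums of its generalized eigenspaces for the eigenvalues with positive and negative real part. They are isotropic planes in duality. We have $E^+=E_c$ at $p$, and therefore along $c$. The zeros of $X$ on $c$ are the points where $\mathcal L$ is an eigenline of $s_X|_{E^+}$. By (T3), either $X$ vanishes on $c$, or $p$ is an isolated zero of $X|_c$.

**Claim.** *If $q\ne p$ lies on $c$ and $\varphi^{-t}q\to p$ as $t\to+\infty$, then $q$ is a collapsing point.*

Let $S$ be the closure of the orbit of $q$. The characteristic polynomial of $s_X$ is constant on $S$. So $E^\pm$ are continuous invariant plane fields over $S$, and $\mathcal L\subset E^+$.

Let $B'\subset B|_S$ be the invariant subbundle of frames in which $E^+=\langle e_0,e_1\rangle$ and $E^-=\langle e_n,e_{n+1}\rangle$. Its structure group consists of block diagonal matrices. The first block $T$ is an upper triangular $2\times2$ matrix, the middle block is in $\mathrm O(n-2)$, and the last block is dual to $T$.

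Fix $\hat q\in B'$ over $q$ and write $\varphi^t(\hat q)=\hat q_tp_t$, with $\hat q_t$ in a compact subset of $B'$. Let $T_t$ be the first block of $p_t$, with $T_te_0=r_te_0$. Invariance of $s_X$ gives
$$T_t\,s_X(\hat q)e_0=r_t\,s_X(\hat q_t)e_0.$$
Since $X(q)\ne0$, the vectors $e_0$ and $s_X(\hat q)e_0$ form a basis of $\langle e_0,e_1\rangle$. Hence $T_t/r_t$ is bounded, and
$$T_t=\begin{pmatrix}r_t&0\\0&r_t\gamma_t\end{pmatrix}\begin{pmatrix}1&\theta_t\\0&1\end{pmatrix}$$
with $\theta_t$ bounded. Accordingly $p_t=d_tn_t$, with $d_t\in G_0$ and $n_t$ in a compact set, so that
$$\varphi^t(\hat q\,n_t^{-1})=\hat q_td_t.$$
The singular values of $\operatorname{Ad}(d_t)$ on $\mathfrak g_{-1}$ are $|\gamma_t|$, $r_t^{-1}$ and $r_t^{-2}|\gamma_t|^{-1}$. Up to bounded factors these are
$$|X(\varphi^tq)|,\qquad\lambda_t(q),\qquad\lambda_t(q)^2/|X(\varphi^tq)|. \tag{4.1}$$

The flow leaves every compact subset of $\mathrm{Conf}(M)$, because $\lambda_t(p)=e^{-at}$. By Lemmas 2.1 and 2.2, it is enough to bound (4.1) along some sequence $t_k\to+\infty$.

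Suppose first that $|X(\varphi^tq)|\to0$. At any limit point of the forward orbit, $\mathcal L$ is an eigenline of $s_X|_{E^+}$ with eigenvalue $\alpha\in\{a,b\}$. At that point $\frac1n\operatorname{div}X=-\alpha$. The limiting direction of the orbit is $\operatorname{Hom}(\mathcal L,E^+/\mathcal L)$, on which $DX$ has eigenvalue $a+b-2\alpha$. Hence
$$\limsup_{t\to+\infty}\frac d{dt}\log\lambda_t(q)\le-a,\qquad \lim_{t\to+\infty}\frac d{dt}\log\frac{\lambda_t(q)^2}{|X(\varphi^tq)|}=-(a+b).$$
So (4.1) is bounded.

Otherwise $\varphi^{t_k}q\to y$ for some $t_k\to+\infty$, with $X(y)\ne0$. We are done unless $\lambda_{t_k}(q)\to\infty$. In that case the reciprocals of (4.1) are bounded. By Lemma 2.1, the maps $\varphi^{-t_k}$ are uniformly Lipschitz near $y$. For large $j$ and $k$ this gives
$$d(\varphi^{t_j-t_k}q,\,q)\le C\,d(\varphi^{t_j}q,\,\varphi^{t_k}q).$$
Letting $k\to\infty$ and then $j\to\infty$ gives $p=q$, a contradiction. This proves the Claim.

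Now suppose that $p$ lies in a non-collapsing set $K$. Choose coordinates $(\sigma,y)\in\mathbb R\times\mathbb R^{n-1}$ at $p$ with $c=\{y=0\}$. For a suitable norm, and some $\varepsilon>0$, we have $\frac d{dt}|y|\le-\varepsilon|y|$ on a small box $R=\{|\sigma|\le r,\ |y|\le r\}$.

If $X$ vanishes on $c$, then $|\dot\sigma|\le C|y|$. So $\varphi^t$ converges uniformly near $p$ to a map into $c$, and $p$ is a collapsing point. This is excluded. We may therefore assume that $p$ is the only zero on the segment $I=R\cap\{y=0\}$.

Since $K$ is the closure of its interior, there are closed balls $D_j\subset K$ converging to $p$. Suppose the forward orbit of some $D_j$ stays in $R$. Its limit set is then a compact invariant subset of $I$, so it is $\{p\}$. The interior of $D_j$ then consists of collapsing points, which is excluded.

So each $D_j$ contains a point whose forward orbit leaves $R$. The first exit times tend to infinity. A subsequence of the exit points converges to a point $q=(\pm r,0)$, and $q\in K$. The backward orbit of $q$ stays in $I$, so it tends to $p$. By the Claim, $q$ is a collapsing point, a contradiction. ∎

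*Proof of Proposition 4.1.* Suppose an ergodic measure $\mu$ on $K$ has $\chi=\frac1n\int\operatorname{div}X\,d\mu\neq0$. Reversing time, assume $\chi<0$. By Lemma 4.2, $\mu$ gives no mass to the zeros of $X$. By recurrence, the Lyapunov exponent in the direction $X$ is zero.

By (2.1) the exponents are $\chi+\chi',\chi,\dots,\chi,\chi-\chi'$ with $\chi'\ge0$. So all the other $n-1$ exponents are negative. By the stable manifold theorem [BP], a typical point $x\in K$ lies in a disc $D$ of codimension one, transverse to $X$, with $\operatorname{diam}\varphi^t(D)\to0$.

Choose $t_k\to+\infty$ with $\varphi^{t_k}x\to y$. Then $\varphi^{t_k}(\varphi^\sigma z)\to\varphi^\sigma y$ uniformly for $z\in D$ and small $\sigma$. So $x$ is a collapsing point, a contradiction.

The first assertion now follows by ergodic decomposition. The second follows by applying the first to limits of orbit averages. ∎

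## 5. Groups of exponential growth

Let $\mathfrak c$ be the Lie algebra of conformal vector fields of $M$.

**Proposition 5.1.** *Assume that $M$ is not conformally flat. Let $X\in\mathfrak c$, and suppose that $\operatorname{ad}X$ has an eigenvalue with non-zero real part. Then this eigenvalue is real and $X$ is everywhere spacelike. Moreover, $X$ and every corresponding eigenvector $Y$ are Killing fields of $g/g(X,X)$.*

*Proof.* Rescale $X$ so that the eigenvalue has real part $-1$, and let $\varphi^t$ be its flow. Let $\mathfrak y\subset\mathfrak c$ be spanned by the real and imaginary parts of an eigenvector, chosen real if the eigenvalue is real.

For $V\in\mathfrak y$ we have $\varphi^t_*V=e^{-t\operatorname{ad}X}V=O(e^t)$ as $t\to-\infty$. So for $V'\in\mathfrak y+\mathbb RX$,
$$\lambda_t(x)^2g_x(V,V')=g_{\varphi^tx}(\varphi^t_*V,\varphi^t_*V')=O(e^t).$$
By Proposition 4.1, on every non-collapsing set,
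$$g(V,V')=0\qquad\text{for }V\in\mathfrak y,\ V'\in\mathfrak y+\mathbb RX. \tag{5.1}$$

In particular, the fields of $\mathfrak y$ are pointwise collinear on the non-empty open set $\{W\ne0\}$. Suppose $V$ and $\phi V$ are conformal on an open set where $V\neq0$. Then the symmetric product of $d\phi$ and $V^\flat$ is a multiple of $g$. It has rank at most two, so it vanishes and $d\phi=0$. A conformal field is determined by its restriction to an open set. Hence $\dim\mathfrak y=1$, and the eigenvalue is real.

Let $[X,Y]=-Y$ with $Y\ne0$, and let $\psi^\sigma$ be the flow of $Y$. Then
$$\varphi^t_*Y=e^tY,\qquad\psi^\sigma_*X=X-\sigma Y,\qquad\varphi^t\psi^\sigma=\psi^{e^t\sigma}\varphi^t.$$
Call a set *admissible* if it is non-collapsing for $\varphi^t$ and invariant under $\psi^\sigma$. The set $\operatorname{supp}W$ is admissible and non-empty.

Let $K$ be any admissible set. We will use two facts.

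- By (5.1), the functions $g(Y,Y)$ and $g(X,Y)$ vanish on $K$. They vanish there to infinite order, since $K$ is the closure of its interior.
- At any zero of $X-\sigma Y$ in $K$, the linearization is skew-symmetric. This follows from Lemma 4.2 after conjugating by $\psi^\sigma$.

*Step 1. The field $Y$ has no zero in $K$.*

Suppose $Y(p)=0$ with $p\in K$. The quadratic term of $g(Y,Y)$ vanishes, so $DY(p)$ has totally isotropic image, and hence rank at most one. The algebra $\mathfrak{co}(1,n-1)$ has no element of rank one, so $DY(p)=0$. Thus $Y$ has the form (2.3), with $\beta\ne0$.

The quadratic term of $g(X,Y)$ gives
$$2\beta(x)g_p(X_p,x)=\beta(X_p)\,g_p(x,x).$$
Comparing ranks shows that $X_p=0$. So $A=DX(p)$ is skew. The cubic term of $g(X,Y)$ is then $-g_p(x,x)\beta(Ax)$, whence $\beta\circ A=0$.

On the other hand, $\operatorname{div}Y=2n\beta(x)+O(|x|^2)$. The linear term of the identity
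$$-\operatorname{div}Y=\operatorname{div}[X,Y]=X(\operatorname{div}Y)-Y(\operatorname{div}X)$$
gives $\beta=-\beta\circ A=0$, a contradiction.

*Step 2. The field $X$ is spacelike on $K$.*

On $K$, the field $X$ is orthogonal to the non-zero null vector $Y$. If $X$ is not spacelike at $p\in K$, then some $X'=X-\sigma Y$ vanishes at $p$. Its linearization $A$ is skew, and $[X',Y]=-Y$ gives $AY_p=Y_p$. Thus
$$d_p\big(g(X',Y)\big)(v)=g(Av,Y_p)=-g(v,Y_p).$$
This is non-zero for some $v$, contradicting the vanishing to infinite order.

Now put $O=\{g(X,X)>0\}$ and $g_0=g/g(X,X)$ on $O$. The flow $\varphi^t$ acts isometrically on $(O,g_0)$.

*Step 3. Some neighbourhood of $K$ has its forward $\varphi^t$-orbit relatively compact in $O$.*

Over $K$, the derivative $D\varphi^t$ preserves the flag $\mathbb RY\subset Y^\perp\subset TM$. It multiplies $Y$ by $e^t$. It is isometric on the Euclidean bundle $Y^\perp/\mathbb RY$. It multiplies $TM/Y^\perp$, trivialized by $g_0(\cdot,Y)$, by $e^{-t}$. Summing a geometric series for the off-diagonal term shows that $D\varphi^t$ is uniformly bounded on $TM/\mathbb RY$ for $t\ge0$.

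Take a continuous one-form $\alpha_0$ along $K$ with $\alpha_0(Y)=1$, and put $\alpha_k=e^{-k}(\varphi^k)^*\alpha_0$. Since $\alpha_1-\alpha_0$ vanishes on $Y$, we have $\alpha_{k+1}-\alpha_k=O(e^{-k})$. So $\alpha_k$ converges to a continuous form $\alpha$. Its kernel is a $\varphi^1$-invariant complement of $\mathbb RY$. Hence $D\varphi^t$ is uniformly bounded on $\ker\alpha$ for $t\ge0$.

Let $\exp$ denote the exponential map of $g_0$, and let $x_0\in K$. Put $x(\sigma)=\psi^\sigma x_0\in K$. The continuous function $\sigma\mapsto\alpha(\exp_{x(\sigma)}^{-1}z)$ equals $-\sigma+o(\sigma)$ when $z=x_0$. It therefore has a zero near $0$ for every $z$ near $x_0$.

Thus every $z$ close to $K$ can be written $z=\exp_xv$, with $x\in K$ and $v\in\ker\alpha$ small. For $t\geq0$, the point
$$\varphi^tz=\exp_{\varphi^tx}(D\varphi^tv)$$
stays in a fixed compact neighbourhood of $K$ in $O$.

*Step 4. Conclusion.*

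Let $\mathcal G$ be the union of all $\varphi^t$-invariant open sets that are relatively compact in $O$.

Suppose an open set $N$ has a forward orbit $N^+$ that is relatively compact in $O$. For $t\ge0$, the set $\varphi^tN^+\subset N^+$ has the same finite $g_0$-volume as $N^+$, so it is dense in $N^+$. Hence $\overline{N^+}$ is invariant, and $N\subset\mathcal G$. The same holds for backward orbits. By Step 3, *every admissible set is contained in $\mathcal G$*. In particular, $\mathcal G\neq\emptyset$.

The set $\mathcal G$ is invariant under $\psi^\sigma$. Indeed, let $N$ be open, $\varphi^t$-invariant and relatively compact in $O$. Then $\varphi^{-t}\psi^\sigma N=\psi^{e^{-t}\sigma}N$ stays in a compact subset of $O$ for large $t$. The previous paragraph gives $\psi^\sigma N\subset\mathcal G$.

At a point $x\in\mathcal G$, the quantity $\lambda_t(x)^2=g_{\varphi^tx}(X,X)/g_x(X,X)$ is bounded away from zero. So $\mathcal G$ contains no collapsing point. Neither does $\overline{\mathcal G}$, since the collapsing points form an open set.

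Thus $\overline{\mathcal G}$ is admissible, so $\overline{\mathcal G}\subset\mathcal G$. By connectedness, $\mathcal G=M$. Hence $X$ is everywhere spacelike and (5.1) holds on all of $M$. Finally,
$$(\mathcal L_Yg_0)(X,X)=-2g_0([Y,X],X)=-2g_0(Y,X)=0.$$
Since $\mathcal L_Yg_0$ is a multiple of $g_0$, the field $Y$ is Killing. ∎

**Proof of Theorem 1, case 1.** Assume that $M$ is not conformally flat. We show that the whole identity component of $\mathrm{Conf}(M)$ is inessential.

By Proposition 5.1 and (ASZ), $\mathfrak c$ contains a copy of $\mathfrak{sl}(2,\mathbb R)$. Let $X_1$ be a hyperbolic element of it. Then $\operatorname{ad}X_1$ is non-zero and diagonalizable over $\mathbb R$ on $\mathfrak c$. By Proposition 5.1, $X_1$ is everywhere spacelike, and it is Killing for $g_1=g/g(X_1,X_1)$.

Let $V\in\mathfrak c$ satisfy $[X_1,V]=cV$, and put $\phi=g_1(V,X_1)$. Then $X_1\phi=c\phi$. Since $\phi$ is bounded, $c\phi=0$. Therefore $(\mathcal L_Vg_1)(X_1,X_1)=2c\phi=0$, and $V$ is Killing for $g_1$. These eigenvectors span $\mathfrak c$. So $H$ preserves $g_1$, contrary to the hypothesis. ∎

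## 6. Heisenberg algebras

We begin with an algebraic lemma. Here $(\ell\wedge m)v=\langle\ell,v\rangle m-\langle m,v\rangle\ell$.

**Lemma 6.1.** *Let $s=\ell\wedge m\neq0$ in $\mathfrak{so}(2,n)$, with $\ell$ null and $m\perp\ell$. Suppose $s=[A_1,A_2]$, where $A_1,A_2\in\mathfrak{so}(2,n)$ commute with $s$. Then $E=\operatorname{span}(\ell,m)$ is totally isotropic. If $h\in\mathrm O(2,n)$ commutes with $A_1$ and $A_2$, then $h|_E\in\mathrm{SL}(E)$ is elliptic or equal to $\pm\mathrm{Id}$.*

*Proof.* Suppose $\langle m,m\rangle\ne0$. Then $s^2$ is a non-zero multiple of $\ell\otimes\ell$. So $A_i\ell=0$, and then $A_im\in\mathbb R\ell$. It follows that $[A_1,A_2]m=0$, whereas $sm\ne0$. Hence $E$ is totally isotropic.

Let $V_0=E^\perp/E$, a Euclidean space. The centralizer of $s$ in $\mathrm O(2,n)$ is
$$(\mathrm{SL}(E)\times\mathrm O(V_0))\ltimes\exp\mathfrak u,\qquad\mathfrak u=(E\otimes V_0)\oplus\mathbb Rs.$$
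The bracket on $E\otimes V_0$ is $[x,y]=\varpi(x,y)s$, where $\varpi$ is the product of an area form on $E$ and the inner product of $V_0$.

Since $(\operatorname{ad}A_1)^2A_2=0$, the semisimple part of $A_1$ commutes with $A_2$. The same holds with the indices exchanged. So we may replace $A_1,A_2$ by their nilpotent parts, which still commute with $h$ and $s$. Their components in $\mathfrak{so}(V_0)$ then vanish. Their components in $\mathfrak{sl}(E)$ are nilpotent and commute, so they are proportional.

After a unimodular change of the pair $(A_1,A_2)$, we have, modulo $s$,
$$A_1=\nu+x,\qquad A_2=y,$$
where $\nu\in\mathfrak{sl}(E)$ is nilpotent, $x,y\in E\otimes V_0$, and $\varpi(x,y)\ne0$.

Up to a factor in $\exp(\mathbb Rs)$, write $h=\exp(w)(T,R)$ with $w\in E\otimes V_0$. Commutation with $A_1$ and $A_2$ gives
$$(T\otimes R)y=y,\quad\varpi(w,y)=0,\quad T\nu T^{-1}=\nu,\quad(T\otimes R)x-x=\nu w.$$
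The first equation shows that $T$ fixes the non-zero semidefinite tensor $yy^*\in\operatorname{Sym}^2E$. So $T$ is not hyperbolic.

Suppose $T$ is parabolic. After replacing $h$ by $h^2$, there is a basis of $E$ with $Te=e$ and $Tf=f+e$. Then $y=e\otimes a$ with $Ra=a$. Also $\nu e=0$ and $\nu f=ce$ for some $c\in\mathbb R$.

Write $x=e\otimes x_1+f\otimes x_2$, and similarly for $w$. The $e$-component of the last equation is
$$Rx_1-x_1+Rx_2=cw_2.$$
Pairing with $a$ gives $\langle x_2,a\rangle=c\langle w_2,a\rangle$. The right side is zero because $\varpi(w,y)=0$. The left side is non-zero because $\varpi(x,y)\ne0$. This is a contradiction. ∎

**Proposition 6.2.** *Let $X,Y,Z$ be conformal fields with $[X,Y]=Z\ne0$ and $[X,Z]=[Y,Z]=0$. If $Z$ and $DZ$ vanish at some point, then the universal cover of $M$ is conformally diffeomorphic to $\widetilde{\mathrm{Ein}}{}^{1,n-1}$.*

*Proof.* Let $\zeta^t$ be the flow of $Z$, and let $S$ be the compact set where $Z$ and $DZ$ vanish.

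*Step 1. The set $S$ contains a closed embedded null geodesic $\Delta$ whose development is onto $\widetilde{\mathbb{RP}}{}^1$.*

Let $p\in S$. By (2.3),
$$\tfrac12D^2Z(v,x)=\beta(v)x+\beta(x)v-g(v,x)\beta^\sharp.$$
If this vanishes for all $x$, taking the trace gives $\beta(v)=0$, and then $v\in\mathbb R\beta^\sharp$. So the kernel of $D^2Z$ has dimension at most one. It contains $X_p$ and $Y_p$, because $X$ and $Y$ commute with $Z$.

Hence $\Omega(X_p,Y_p)=0$. By (T1), at $p$ we have $s_Z=[s_Y,s_X]$, and $s_X,s_Y$ commute with $s_Z$. By (T2) and Lemma 6.1, $s_Z\in\Lambda^2E$ for an isotropic plane $E\supset\mathcal L_p$.

Let $\Delta$ be the null geodesic through $p$ with $E_\Delta=E$. The parallel transport of $s_Z(p)$ along $\Delta$ lies in $\Lambda^2E_\Delta$, so it annihilates $\mathcal L$. It therefore solves the linear differential equation in (T1), and so it equals $s_Z$. Thus $\Delta\subset S$.

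The equations $DZ=0$ have rank at least $n-1$ at $p$, so near $p$ the set $S$ lies in a smooth curve. Therefore $S$ is a compact one-dimensional submanifold, and $\Delta$ is an embedded circle. Its tangent line is the kernel of $D^2Z$, so $X$ and $Y$ are tangent to it.

By (T1), the holonomy $h$ of $\nabla$ around $\Delta$ commutes with $s_X$ and $s_Y$. The development of the universal cover of $\Delta$ is a diffeomorphism onto an open interval of $\widetilde{\mathbb{RP}}{}^1$. A lift of $h|_E$ preserves this interval and acts freely on it. If the interval had an endpoint, the lift would fix it, so $h|_E$ would be hyperbolic or parabolic. Lemma 6.1 excludes this.

*Step 2. On some open set, $\zeta^t$ converges to a submersion into $\Delta$ as $t\to+\infty$.*

Choose $b\in B$ over $p\in\Delta$ so that $s=s_Z(b)$ sends $e_1\mapsto e_0$ and $e_{n+1}\mapsto-e_n$, and annihilates the other basis vectors. Then $E=\langle e_0,e_n\rangle$.

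The elements $s$ and $\xi=\xi_{e_1}$ generate a copy of $\mathfrak{sl}(2,\mathbb R)$. For $t,\tau\ge0$ and $\rho=1+t\tau$, a $2\times2$ computation gives
$$e^{ts}e^{\tau\xi}=e^{\tau\xi/\rho}\,d_\rho\,e^{ts/\rho},\qquad d_\rho=\operatorname{diag}(\rho,\rho^{-1},I_{n-2},\rho,\rho^{-1}).$$
Put $b_\tau=\exp(b,\tau\xi)$ for small $\tau\ge0$. Then
$$\zeta^t(b_\tau)=b_{\tau/\rho}\,d_\rho\,e^{ts/\rho}.$$
Indeed, as curves in $\tau$, both sides start at $be^{ts}$ and have $\omega$-velocity $\xi$. For the right side this follows from the group identity and the equivariance of $\omega$.

Fix $\tau>0$ and let $t\to+\infty$. Then $b_\tau e^{-ts/\rho}\to b_\tau e^{-s/\tau}$ and $b_{\tau/\rho}\to b$. On $\mathfrak g_{-1}$, the map $\operatorname{Ad}(d_\rho)=\operatorname{diag}(\rho^{-2},\rho^{-1}I_{n-2},1)$ tends to the projection onto $\mathbb R\xi_{e_n}$. The chart at $b$ sends this line to $\Delta$. Formula (2.2) now proves Step 2.

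*Step 3. The manifold $M$ is conformally flat.*

Let $U\neq\emptyset$ be the set of points near which $(\zeta^k)_{k\in\mathbb N}$ converges uniformly to a submersion into $\Delta$. Let $\kappa$ be the null line field orthogonal to the fibres. We claim that a null geodesic $c:[0,1]\to M$ with $c(0)\in U$ and $c'(0)\notin\kappa$ lies entirely in $U$.

For null $v$ near $c'(0)$, let $c_v$ and $\gamma_{k,v}$ be the geodesics with initial vectors $v$ and $D\zeta^kv$. Write $\zeta^k\circ c_v=\gamma_{k,v}\circ\theta_{k,v}$. The $\gamma_{k,v}$ converge to a maximal geodesic $\gamma_v$ running around $\Delta$, uniformly on compact subintervals of its domain.

Choose developments $\operatorname{dev}c_v$ continuously in $v$, and normalize those of $\gamma_{k,v}$ by
$$(\operatorname{dev}\gamma_{k,v})\circ\theta_{k,v}=\operatorname{dev}c_v.$$
By (F), the convergence near $c(0)$ is $C^\infty$. So the 2-jets of $\operatorname{dev}\gamma_{k,v}$ at $0$ converge to an invertible 2-jet. These developments therefore converge to a development of $\gamma_v$, which is a diffeomorphism onto $\widetilde{\mathbb{RP}}{}^1$ by Step 1.

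It follows that $\theta_{k,v}$ converges uniformly on $[0,1]$, locally uniformly in $v$. So $\zeta^k$ converges uniformly on a connected neighbourhood of $c$ to a map into $\Delta$. By (F) this map has rank one. This proves the claim.

Apply Lemma 3.1 with $U_0=U_1=U$. Since $n\geq3$, the set $U$ is dense in a neighbourhood of each point of $\overline U$. So $\overline U$ is open, and $\overline U=M$. Proposition 3.2 gives $W=0$.

*Step 4. The developing map $\mathcal D:\widetilde M\to\widetilde{\mathrm{Ein}}{}^{1,n-1}$ is a diffeomorphism.*

The map $\mathcal D$ intertwines the lift of $\zeta^t$ with the lift $\zeta_0^t$ of the flow $[x]\mapsto[x+t\,sx]$ on $\mathrm{Ein}^{1,n-1}$. The circle $\mathbb P(E)$ generates the fundamental group of $\mathrm{Ein}^{1,n-1}$, so its preimage $\Delta_0$ is a properly embedded line. Off $\Delta_0$, the flow $\zeta_0^t$ converges locally uniformly to a map into $\Delta_0$ as $t\to+\infty$.

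By Step 1, $\mathcal D$ maps a lift of $\Delta$ diffeomorphically onto $\Delta_0$. So $\mathcal D$ has a section $j_0$ over a tubular neighbourhood $N$ of $\Delta_0$. For $z\notin\Delta_0$ put
$$j(z)=\zeta^{-t}j_0(\zeta_0^tz),\qquad t\text{ large}.$$
This does not depend on large $t$, and it defines a smooth section of $\mathcal D$ off $\Delta_0$.

The sections $j$ and $j_0$ agree at any point whose forward orbit stays in $N$. Hence they agree on the connected set $N\setminus\Delta_0$, and they glue to a global section. The image of a global section of a local diffeomorphism is open and closed. So $\mathcal D$ is a diffeomorphism. ∎

### End of the proofs

**Proof of Theorem 2.** By (P), the last non-zero term of the lower central series is a line $\mathbb RZ$, where $Z$ and $DZ$ have a common zero. This line is central and is spanned by a bracket $[X,Y]$. Apply Proposition 6.2. ∎

**Proof of Theorem 1, case 2.** By case 1, we may assume that a Levi subgroup $H_1$ of $H$ is compact. Let $R$ be the radical of $H$. If $R$ preserved a metric in the conformal class, its average over $H_1$ would be invariant under $H=H_1R$, because $R$ is normal. So $R$ is essential. By (P), its nilradical is essential. This is the nilradical of $H$, which is non-abelian, so Theorem 2 applies. ∎
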